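\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GG}{\mathbf{G}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\title[Nearly Ramanujan Cayley graphs]{Nearly Ramanujan Cayley graphs of $\SL_d(\mathbb{Z}/p\mathbb{Z})$ and other groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G=\SL_d(\mathbb{Z}/p\mathbb{Z})$, or, more generally, let $G$ be the group of $\mathbb{F}_q$-points of a simply connected simple algebraic group of fixed rank. Choose $k$ elements of $G$ at random. The resulting Cayley graph has almost the largest spectral gap that a $2k$-regular graph can have.

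More exactly, let $\epsilon>0$, and let $k$ be fixed and sufficiently large. Then, with probability tending to $1$ as $|G|\to\infty$, all non-trivial eigenvalues of the graph are at most $2\sqrt{2k-1}+\epsilon$ in absolute value. One can take $\epsilon=O(k^{-1/6}\log k)$. The term $2\sqrt{2k-1}$ cannot be lowered. We draw consequences for growth and diameters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Growth, expansion and optimal expansion}
Let $G$ be a finite group and let $g_1,\dotsc,g_k\in G$. The Cayley graph $\Gamma=\Gamma(G;g_1,\dotsc,g_k)$ joins each $x\in G$ to the $2k$ elements $g_i^{\pm1}x$. Write $\lambda(\Gamma)$ for the norm of its adjacency operator on functions of mean zero. One can ask for three things, each more demanding than the last.
\begin{enumerate}
\item\label{it:growth} {\em Growth.} A generating set that is not already very large should become much larger when multiplied by itself.
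\item\label{it:exp} {\em Expansion.} We should have $\lambda(\Gamma)\leq 2k-\epsilon$, with $\epsilon>0$ independent of $|G|$.
\item\label{it:opt} {\em Optimal expansion.} The number $\lambda(\Gamma)$ should be close to $2\sqrt{2k-1}$, the spectral radius of the $2k$-regular tree \cite{Ke}. By the Alon--Boppana theorem \cite{Ni}, $\lambda(\Gamma)\geq 2\sqrt{2k-1}-o(1)$ as $|G|\to\infty$.
\end{enumerate}

Helfgott proved (\ref{it:growth}) for $\SL_2(\mathbb{Z}/p\mathbb{Z})$ \cite{He1} and for $\SL_3(\mathbb{Z}/p\mathbb{Z})$ \cite{He2}. Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} extended it to all simple groups of Lie type of bounded rank. Much of the interest of these theorems comes from (\ref{it:exp}). Bourgain and Gamburd \cite{BG} deduced from \cite{He1} that random Cayley graphs of $\SL_2(\mathbb{Z}/p\mathbb{Z})$ are expanders, and Breuillard, Green, Guralnick and Tao \cite{BGGT} did the same in bounded rank. Becker and Breuillard \cite{BB} have recently treated all generating sets, for all primes outside a sparse set. The gaps obtained in this way depend on the exponents in the growth theorems, and are far from (\ref{it:opt}).

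Graphs with $\lambda(\Gamma)\leq 2\sqrt{2k-1}$ are called {\em Ramanujan}. Special generators of $\PSL_2(\mathbb{Z}/p\mathbb{Z})$, coming from arithmetic, give such graphs \cite{LPS}, \cite{Mar}. For typical generators, the computations of Lafferty and Rockmore \cite{LR} and of Rivin and Sardari \cite{RS} point to the following statement; see also the survey \cite{Ma}.

\begin{conj}
Let $k\geq2$ and $\epsilon>0$. Choose $g_1,\dotsc,g_k\in\SL_2(\mathbb{Z}/p\mathbb{Z})$ independently and uniformly. Then $\lambda(\Gamma)\leq2\sqrt{2k-1}+\epsilon$ with probability tending to $1$ as $p\to\infty$.
\end{conj}

For random regular graphs, the corresponding statement is Alon's conjecture \cite{Al}. Friedman first obtained it with an error $O(\log k)$ in place of $\epsilon$ \cite{Fr1}, and later in full \cite{Fr2}. Simpler arguments give errors $1$ and $O(k^{-1/2})$ (\cite{Pu}, \cite{FP}). These proofs draw on a great deal of randomness, as a graph on $N$ vertices is chosen from about $N^{kN}$ possibilities. A group of order $N$ offers only $N^k$ choices of generators.

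Sharp results on random Cayley graphs have accordingly needed many generators. Alon and Roichman \cite{AR} obtained expansion in every group for $k\gg\log|G|$. Brailovskaya and van Handel \cite{BvH} obtained $\lambda(\Gamma)\sim2\sqrt{2k}$ in groups without small representations, when $k$ exceeds a power of $\log|G|$. For fixed $k$, I know of no earlier bound of order $\sqrt{k}$ for random generators, even in $\SL_2$. (Specially constructed generators with $\lambda(\Gamma)\leq k^{1/2+o(1)}$ are given in \cite{JMRW}.)

\subsection{Main result}
We prove the conjecture for every $\epsilon>0$ and every $k$ large enough in terms of $\epsilon$. The proof works in any fixed rank.

\begin{main}
There is an absolute constant $C$ with the following property. Fix integers $r\geq1$ and $k\geq C(\log 2r)^6$. Let $\GG$ be a simply connected, absolutely almost simple algebraic group of rank $r$ over $\mathbb{F}_q$, and let $G=\GG(\mathbb{F}_q)$. Choose $g_1,\dotsc,g_k\in G$ independently and uniformly. Then
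\begin{equation}\label{eq:main}
\lambda(\Gamma(G;g_1,\dotsc,g_k))\leq 2\sqrt{2k-1}+C\,\frac{\log(kr)}{k^{1/6}}
\end{equation}
with probability tending to $1$ as $q\to\infty$.
\end{main}

Here rank means rank over the algebraic closure. The groups covered include $\SL_d(\mathbb{F}_q)$, $\SU_d(\mathbb{F}_q)$ and $\Sp_{2d}(\mathbb{F}_q)$. The bound passes to $G/Z(G)$, and so applies to all finite simple groups of Lie type of bounded rank other than the Suzuki and Ree groups. It also passes to every Schreier graph of $G$.

The error in (\ref{eq:main}) is additive and tends to $0$ with $k$. It does not tend to $0$ with $q$. Thus the theorem falls short of the full conjecture, in which $k$ is fixed first and $\epsilon$ is then arbitrary; see \S\ref{subs:todo}.

\subsection{Consequences}
Let $S=\{g_1^{\pm1},\dotsc,g_k^{\pm1}\}$. In both corollaries, $r$ and $\epsilon\in(0,1)$ are given, $k$ is fixed and large enough in terms of them, and the conclusion holds with probability tending to $1$ as $q\to\infty$.

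\subsubsection{Growth of sets}
No set can grow by a factor of more than $2k$ when multiplied by $S$. All small sets come within a factor of about $4$ of this.
\begin{cor}\label{cor:growth}
Every $A\subset G$ with $|A|\leq\epsilon|G|/k$ satisfies $|S\cdot A|\geq(1-\epsilon)\frac{k}{2}|A|$.
\end{cor}

\subsubsection{Diameters}
Counting words shows that the diameter of $\Gamma$ is at least $\log|G|/\log 2k-1$. We come within a factor of about $2$ of this.
\begin{cor}\label{cor:diam}
We have $\diam(\Gamma)\leq(2+\epsilon)\log|G|/\log2k$.
\end{cor}

\subsection{Outline}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:move} shows that a random element moves a small subspace of a representation almost entirely off itself. Section \ref{sec:remove} is linear algebra, and is the heart of the matter. The two are combined in \S\ref{sec:count}, and the main theorem is proved in \S\ref{sec:concl}.

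\subsubsection{Plan of proof}
Fix a non-trivial irreducible representation $\rho$, and put $Y_i=\rho(g_i)+\rho(g_i)^{-1}$ and $T=\sum_iY_i$. Call an eigenvalue of $T$ an {\em outlier} if it lies somewhat beyond $2\sqrt{2k}$. Since the $g_i$ satisfy no short relations, the proportion of outliers is at most $q^{-\delta}$, where $\delta$ is a negative power of $k$. We must get from there to no outliers at all.

Let $v$ be a unit eigenvector for an outlier $\nu$, so that $\nu=\sum_i\langle v,Y_iv\rangle$. Remove the $i$th generator. Then $v$ stays close to the span of the outliers of $T-Y_i$, and we can bound $\langle v,Y_iv\rangle$ by a quadratic form on that subspace. This form is a scalar plus an error. The $k$ scalars add up to less than $\nu$, and so the errors must be large on $v$.

On the other hand, the subspace is small and does not depend on $g_i$. This forces the errors to be small on nearly all of it. The upshot is that, if $k-1$ generators give a proportion $f$ of outliers, then $k$ generators give a proportion of about $f^{13/12}$, at the price of raising the threshold a little. After $O(\log kr)$ steps nothing is left.

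If all we know is $\|Y_i\|\leq2$, each step raises the threshold by a constant. We therefore run the argument twice. The first time, we give one generator the weight $k^{1/3}$. The result tells us that a single generator is a very weak perturbation near the edge of the spectrum. The second time, each step costs only $O(k^{-1/6})$.

\subsubsection{Tools}
We use no growth theorem and no sum-product theorem. What we need about $G$ is the size and number of its irreducible representations, together with Borel's theorem on word maps.

Several ideas are borrowed. Counting short words first, and using the large dimension of representations afterwards, is the scheme of Sarnak and Xue \cite{SX}, taken up in \cite{BG}. Lemma \ref{lem:generic} is the girth argument of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV}. The first case of Prop.\ \ref{prop:move} is a quasirandomness estimate in the manner of Gowers \cite{Go}. Removing an independent piece of a random matrix in order to obtain a self-consistent equation is a classical device \cite{Pa}, and Lemma \ref{lem:cavity} is a one-sided substitute for the Schur complement formula. The point here is to apply that device only on the span of the outliers, where very little randomness is needed, and to iterate.

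\section{Notation and preliminaries}\label{sec:prelim}

\subsection{General notation}
Representations are complex and unitary. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. For self-adjoint operators, $A\leq B$ means that $B-A$ is positive semidefinite; a real number stands for the corresponding scalar operator. We write $[n]=\{1,\dotsc,n\}$.

Throughout, $G=\GG(\mathbb{F}_q)$ is as in the main theorem, and
\[Q=q^r.\]
In \S\S\ref{sec:prelim}--\ref{sec:count}, the rank $r$ and the parameters called $n$, $s$, $t$, $\alpha$, $\beta$, $\gamma$, $\lambda$ are fixed, and $q$ is large in terms of them. The constants implied by $\ll$ and $O(\cdot)$ may depend on these parameters. They never depend on $q$, on $\GG$, on a representation or on elements of $G$.

\subsection{Characters}
\begin{lem}\label{lem:chars}
\begin{enumerate}
\item[(a)] $q^{\dim\GG}\ll|G|\ll q^{\dim\GG}$, and $\dim\GG\leq4r^2$.
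\item[(b)] Every non-trivial irreducible representation of $G$ has dimension $\gg Q$.
\item[(c)] There are $\ll Q$ irreducible representations of $G$.
\item[(d)] If $w\in G$ is regular semisimple and $\chi$ is a non-trivial irreducible character, then $|\chi(w)|\ll\chi(1)^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) comes from the order formulae. Part (b) is due to Landazuri and Seitz \cite{LS}. For (c), see \cite[Thm.\ 1.1]{FG}.

Since $\GG$ is simply connected, centralisers of semisimple elements are connected \cite{St}. Hence the centraliser of a regular semisimple $w$ is a maximal torus, and has at most $(q+1)^r$ points over $\mathbb{F}_q$. By the second orthogonality relation, $|\chi(w)|^2\leq(q+1)^r$. Now (d) follows from (b).
\end{proof}

\subsection{Short words}
Fix $n\geq3$ and put
\begin{equation}\label{eq:L}
L=\left\lfloor\frac{\log q}{10\log n}\right\rfloor.
\end{equation}
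Call a tuple of elements of $G$ {\em generic} if every non-trivial reduced word of length at most $L$ in them takes a regular semisimple value.

\begin{lem}\label{lem:generic}
A uniformly random tuple $(g_0,\dotsc,g_n)\in G^{n+1}$ is generic with probability tending to $1$ as $q\to\infty$.
\end{lem}
\begin{proof}
Embed $\GG$ over $\mathbb{F}_q$ in some $\SL_m$, with $m$ and the degree of $\GG$ bounded in terms of $r$. Let $\Delta(g)$ be the coefficient of $X^r$ in $\det(X+1-\Ad(g))$. This is a polynomial of bounded degree, and it is non-zero exactly when $g$ is regular semisimple.

Let $w$ be a non-trivial reduced word of length at most $L$. Borel's theorem \cite{Bo} states that the word map $w:\GG^{n+1}\to\GG$ is dominant. Hence $\Delta\circ w$ is a polynomial of degree $O(L)$ that does not vanish identically on the irreducible variety $\GG^{n+1}$. By Bezout's theorem, its zero set has degree $O(L)$.

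An affine variety of pure dimension $e$ and degree $E$ has at most $Eq^e$ points with coordinates in $\mathbb{F}_q$. By Lemma \ref{lem:chars}(a), the probability that $\Delta(w(g_0,\dotsc,g_n))=0$ is therefore $O(L/q)$. There are at most $2(2n+2)^L\leq2n^{2L}\leq2q^{1/5}$ words to consider.
\end{proof}

\subsection{The free group}
Let $x_j$, $j\in J$, be finitely many free generators of a free group. Let $t_j\geq0$, and consider the element
\[b=\sum_{j\in J}t_j(x_j+x_j^{-1})\]
of the group algebra. Its {\em spectral measure} is the compactly supported probability measure $\mu$ on $\mathbb{R}$ such that, for every polynomial $h$, the coefficient of the identity in $h(b)$ is $\int h\,d\mu$.

\begin{lem}\label{lem:free}
Let $\sigma>0$ satisfy $\sigma^2\geq2\sum_jt_j^2$. Then $\mu$ is supported in $[-2\sigma,2\sigma]$. Moreover, if $\kappa>0$ and $z\geq2\sigma(1+8\kappa^2)$, then
\[\int\frac{d\mu(x)}{z-x}\leq\frac{1}{\sigma(1+4\kappa)}.\]
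\end{lem}
\begin{proof}
The odd moments of $\mu$ vanish. Consider a word of length $2\ell$ that equals the identity. The reduced lengths of its prefixes form a Dyck path. The word is determined by that path and by the letters at the upward steps, since each downward step cancels one of those letters. Hence
\[\int x^{2\ell}\,d\mu\leq c_\ell\,\sigma^{2\ell},\]
where $c_\ell\leq4^\ell$ is the $\ell$th Catalan number. This gives the first statement.

Write $z=\sigma(y+1/y)$ with $y>1$. Then
\[\int\frac{d\mu(x)}{z-x}\leq\sum_{\ell\geq0}\frac{c_\ell\,\sigma^{2\ell}}{z^{2\ell+1}}=\frac1{\sigma y}.\]
Finally, $(y-1)^2\geq y+1/y-2\geq16\kappa^2$, and so $y\geq1+4\kappa$.
\end{proof}

\section{Moving a subspace by a random element}\label{sec:move}

Let $x$ be a uniformly random element of $G$. We call a random element $W$ of $G$ {\em admissible} if it has one of the following forms, where $e=\pm1$ and $w\in G$ is fixed:
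\begin{equation}\label{eq:adm}
x^e,\qquad x^ewx^e,\qquad x^ewx^{-e}\ \text{ with $w$ regular semisimple.}
\end{equation}

\begin{lem}\label{lem:avg}
Let $W$ be admissible, and let $\tau$ be a non-trivial irreducible representation of $G$, of dimension $d_\tau$. Then $\|\E\,\tau(W)\|\ll d_\tau^{-1/2}$.
\end{lem}
\begin{proof}
We may assume $e=1$. In the first case the average is $0$. In the third it is the scalar $\tr\tau(w)/d_\tau$, by Schur's lemma, and Lemma \ref{lem:chars}(d) applies.

In the second case, write $xwx=(xw)^2w^{-1}$ and note that $xw$ is uniform. The operator $\E\,\tau(x^2)$ commutes with $\tau(G)$, and so is a scalar. Its trace is the Frobenius--Schur indicator of $\tau$, which is $0$ or $\pm1$. Hence its norm is at most $1/d_\tau$.
\end{proof}

\begin{prop}\label{prop:move}
Let $\rho$ be an irreducible representation of $G$ of dimension $D$. Let $P$ be an orthogonal projection of rank $fD>0$ on the space of $\rho$, and put
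\[\psi(g)=\frac{\|P\rho(g)P\|_{\HS}^2}{fD}.\]
Then, for every admissible $W$ and every $\gamma>0$,
\[\E\,\psi(W)^\gamma\ll f^{\gamma/12}+Q^{-1/12}.\]
\end{prop}
\begin{proof}
Since $0\leq\psi\leq1$, it is enough to show that
\begin{equation}\label{eq:tail}
\Prob\left(\psi(W)>2f^{1/12}\right)\ll Q^{-1/12}.
\end{equation}

Let $\pi$ be the representation of $G$ by conjugation on the operators on the space of $\rho$, with the Hilbert--Schmidt inner product. The vector $\xi=P/\sqrt{fD}$ has norm $1$, and $\psi(g)=\langle\pi(g)\xi,\xi\rangle$. Write $\xi=\sum_\tau\xi_\tau$ as a sum of isotypic components. The invariant vectors of $\pi$ are the scalars, because $\rho$ is irreducible. Hence the invariant component $\xi_1$ satisfies
\[\E\,\psi(x)=\|\xi_1\|^2=f.\]

{\em Case 1: $f\geq Q^{-2}$.} Put $\xi'=\xi-\xi_1$ and $\phi(g)=\psi(g)-f=\langle\pi(g)\xi',\xi'\rangle$. By Schur orthogonality and Lemma \ref{lem:chars}(b),
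\[\E\,\phi(x)^2\leq\sum_{\tau\neq1}\frac{\|\xi_\tau\|^4}{d_\tau}\ll\frac1Q.\]
The function $\phi^2$ is the matrix coefficient of $\xi'\otimes\xi'$ in $\pi\otimes\pi$. The invariant component of that vector contributes $\E\,\phi(x)^2$ to $\E\,\phi(W)^2$. By Lemmas \ref{lem:avg} and \ref{lem:chars}(b), the other components together contribute $O(Q^{-1/2})$. Thus $\E\,\phi(W)^2\ll Q^{-1/2}$, and
\[\Prob\left(\phi(W)>f^{1/12}\right)\ll Q^{-1/2}f^{-1/6}\leq Q^{-1/6}.\]
As $f\leq f^{1/12}$, this gives (\ref{eq:tail}).

{\em Case 2: $f<Q^{-2}$.} Let $\chi_\tau$ be the character of $\tau$. Since $\psi\geq0$,
\[\|\xi_\tau\|^2=d_\tau\,\E\left(\overline{\chi_\tau(x)}\,\psi(x)\right)\leq d_\tau^2f.\]
We use this bound when $d_\tau\leq X$, and $\sum_\tau\|\xi_\tau\|^2=1$ for the remaining $\tau$. By Lemmas \ref{lem:avg} and \ref{lem:chars}(c),
\[\E\,\psi(W)\ll\sum_\tau\|\xi_\tau\|^2d_\tau^{-1/2}\ll QfX^{3/2}+X^{-1/2}.\]
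The choice $X=(Qf)^{-1/2}$ gives $\E\,\psi(W)\ll(Qf)^{1/4}\leq f^{1/8}$. By Markov's inequality, the probability in (\ref{eq:tail}) is $\ll f^{1/24}\leq Q^{-1/12}$.
\end{proof}

\section{Removing a generator}\label{sec:remove}

\subsection{The contribution of one summand}
The following lemma bounds the contribution of $Y$ to a large eigenvalue of $B+Y$. The bound involves only the part of the eigenvector on which $B$ is already large.

\begin{lem}\label{lem:cavity}
Let $B$ and $Y$ be self-adjoint operators on a finite-dimensional Hilbert space. Let $0\leq\alpha\leq1/3$, $\beta>0$ and $\lambda\in\mathbb{R}$, and suppose that
\begin{equation}\label{eq:form}
Y\leq\alpha(\lambda-B)+\beta.
\end{equation}
Let $P$ be the spectral projection of $B$ for $[\lambda-4\beta,\infty)$, and define
\begin{equation}\label{eq:h0}
h_0(x)=\frac{4}{(2-3\alpha)\max(\lambda-3\beta-x,\;\beta)}.
\end{equation}
If $v$ is an eigenvector of $B+Y$ with eigenvalue at least $\lambda$, then
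\[\langle v,Yv\rangle\leq\left\langle Pv,\;(Y+Yh_0(B)Y)\,Pv\right\rangle.\]
\end{lem}
\begin{proof}
Let $\nu\geq\lambda$ be the eigenvalue. Put $u=Pv$ and $z=v-u$. We have $(\nu-B)v=Yv$. Take the inner product with $z$. Since $P$ commutes with $B$, we obtain
\begin{equation}\label{eq:eig}
\langle z,Yu\rangle+\langle z,Yz\rangle-\langle z,(\nu-B)z\rangle=0.
\end{equation}
In particular $\langle z,Yu\rangle$ is real, and so
\[\langle v,Yv\rangle-\langle u,Yu\rangle=2\langle z,Yu\rangle+\langle z,Yz\rangle.\]
We add twice (\ref{eq:eig}) to the right side, and then use (\ref{eq:form}), $\nu\geq\lambda$ and $2-3\alpha\geq1$:
\[\begin{aligned}
\langle v,Yv\rangle-\langle u,Yu\rangle
&=4\langle z,Yu\rangle+3\langle z,Yz\rangle-2\langle z,(\nu-B)z\rangle\\
&\leq4\langle z,Yu\rangle-(2-3\alpha)\langle z,(\lambda-3\beta-B)z\rangle.
\end{aligned}\]
The vector $z$ lies in the spectral subspace where $\lambda-3\beta-B>\beta$. Hence, with $H=h_0(B)$, the last line equals
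\[4\langle z,Yu\rangle-4\langle z,H^{-1}z\rangle
=\langle Yu,HYu\rangle-\left\|H^{1/2}Yu-2H^{-1/2}z\right\|^2,\]
which is at most $\langle Yu,HYu\rangle$.
\end{proof}

\subsection{Setup}\label{subs:setup}
The notation introduced now remains in force until the end of \S\ref{sec:count}. Fix an integer $n\geq1$ and real numbers $t\geq0$, $\alpha\geq0$, $\beta>0$. Put
\begin{equation}\label{eq:params}
\sigma=\sqrt{2n+2t^2},\qquad\kappa=\alpha+\frac{t+1}{\sigma},\qquad\lambda_0=2\sigma(1+8\kappa^2)+3\beta.
\end{equation}
We assume that $\kappa\leq1/10$. This implies that $n\geq49$, $t\leq n$ and $\sigma^2\leq4n$.

Let $g_0,g_1,\dotsc,g_n\in G$. Let $\rho$ be a non-trivial irreducible representation of $G$ of dimension $D$, and let $\varepsilon=\pm1$. (The sign allows us to treat both ends of the spectrum at once.) For $I\subset[n]$, define
\[Y_i=\varepsilon\left(\rho(g_i)+\rho(g_i)^{-1}\right),\qquad T_I=tY_0+\sum_{i\in I}Y_i.\]
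Let $f_I(\lambda)$ be the number of eigenvalues of $T_I$ in $[\lambda,\infty)$, counted with multiplicity and divided by $D$. We write $I-i$ for $I\setminus\{i\}$.

The operator $T_I$ is the image of
\[b_I=t(x_0+x_0^{-1})+\sum_{i\in I}(x_i+x_i^{-1})\]
under the representation $x_i\mapsto\varepsilon\rho(g_i)$ of the free group. Lemma \ref{lem:free} applies to the spectral measure $\mu_I$ of $b_I$, with $\sigma$ as in (\ref{eq:params}).

\subsection{Adding up the contributions}
\begin{prop}\label{prop:sum}
Let $\lambda\geq\lambda_0$ and let $I\subset[n]$ be non-empty. For each $i\in I$ there is a finite set $\mathcal{W}_i$ of words, depending only on $I$, $\lambda$ and the fixed parameters, such that the following statements hold.
\begin{enumerate}
\item[(a)] Every word in $\mathcal{W}_i$ has the form $x_i^e$, $x_i^ewx_i^e$ or $x_i^ewx_i^{-e}$. Here $e=\pm1$, and $w$ is a reduced word in the letters $x_j$, $j\in\{0\}\cup(I-i)$, non-trivial in the last case.
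\item[(b)] Suppose that $Y_i\leq\alpha(\lambda_0-T_{I-i})+\beta$ for every $i\in I$. Let $P_i$ be the spectral projection of $T_{I-i}$ for $[\lambda-4\beta,\infty)$. Then
\[f_I(\lambda)\ll\frac1D\sum_{i\in I}\ \sum_{W\in\mathcal{W}_i}\left\|P_i\,\rho(W(g_0,\dotsc,g_n))\,P_i\right\|_{\HS}^2.\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $h_0$ be as in (\ref{eq:h0}). It is continuous and positive. Choose a real polynomial $h$ with
\[h_0\leq h\leq h_0+\frac1{2n}\quad\text{on }[-4n,4n].\]
This interval contains the spectrum of $T_{I-i}$ and the support of $\mu_{I-i}$. Let $c=\int h\,d\mu_{I-i}$; this number is positive and does not depend on $i$.

Put $y_i=x_i+x_i^{-1}$. The element $h(b_{I-i})$ is $c$ plus a linear combination of non-trivial reduced words not involving $x_i$. Hence
\[y_i+y_i\,h(b_{I-i})\,y_i=2c+\Xi_i,\]
where $\Xi_i$ is a linear combination of words of the kinds listed in (a). Let $\mathcal{W}_i$ be the set of these words, and let $X_i$ be the image of $\Xi_i$ under $x_j\mapsto\varepsilon\rho(g_j)$.

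Let us estimate $c$. We have $\lambda-3\beta\geq2\sigma(1+8\kappa^2)$, and so Lemma \ref{lem:free} gives
\[c\leq\frac{4}{2-3\alpha}\int\frac{d\mu_{I-i}(x)}{\lambda-3\beta-x}+\frac1{2n}
\leq\frac{2}{\sigma(1-\frac32\alpha)(1+4\kappa)}+\frac1{2n}.\]
By the definition of $\kappa$, and because $\kappa\leq1/10$,
\[\left(1-\tfrac32\alpha\right)\left(1-\tfrac{t+1}{\sigma}\right)(1+4\kappa)\geq\left(1-\tfrac32\kappa\right)(1+4\kappa)\geq1.\]
Since $2n\leq\sigma^2$, it follows that
\begin{equation}\label{eq:budget}
2nc\leq2\sigma\left(1-\frac{t+1}\sigma\right)+1=2\sigma-2t-1.
\end{equation}

Now assume the hypothesis in (b), and let $v$ be a unit eigenvector of $T_I$ with eigenvalue $\nu\geq\lambda$. As $\lambda\geq\lambda_0$, we may apply Lemma \ref{lem:cavity} with $B=T_{I-i}$ and $Y=Y_i$. Using $h_0(B)\leq h(B)$ and $\|P_iv\|\leq1$, we obtain
\[\langle v,Y_iv\rangle\leq\langle P_iv,(2c+X_i)P_iv\rangle\leq2c+\langle v,P_iX_iP_iv\rangle.\]
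Put $Z=\sum_{i\in I}P_iX_iP_i$. We sum over $i$ and use $\|Y_0\|\leq2$ and (\ref{eq:budget}):
\[2\sigma\leq\nu=t\langle v,Y_0v\rangle+\sum_{i\in I}\langle v,Y_iv\rangle\leq2\sigma-1+\langle v,Zv\rangle.\]
Thus $\langle v,Zv\rangle\geq1$.

There are $Df_I(\lambda)$ orthonormal eigenvectors to which this applies. Hence $Df_I(\lambda)\leq\|Z\|_{\HS}^2$. Expanding each $X_i$ and applying Cauchy's inequality, we obtain (b).
\end{proof}

\section{Counting outliers}\label{sec:count}

\subsection{A first bound}
\begin{lem}\label{lem:first}
Let $I\subset[n]$. If the tuple $(g_i)_{i\in\{0\}\cup I}$ is generic, then
\[f_I(\lambda_0)\ll q^{-1/n^2}.\]
\end{lem}
\begin{proof}
Let $\ell=\lfloor L/2\rfloor$, with $L$ as in (\ref{eq:L}), and expand $b_I^{2\ell}$. The coefficient of the identity is at most $(2\sigma)^{2\ell}$, by Lemma \ref{lem:free}. The other coefficients add up to at most $(4n)^{2\ell}\leq n^{2L}\leq q^{1/5}$.

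The words that carry these other coefficients take regular semisimple values $w$. By Lemma \ref{lem:chars}(b) and (d), they satisfy $|\tr\rho(w)|/D\ll Q^{-1/2}$. Hence
\[\lambda_0^{2\ell}f_I(\lambda_0)\leq\frac1D\tr T_I^{2\ell}\leq(2\sigma)^{2\ell}+O\left(q^{1/5}Q^{-1/2}\right)\ll(2\sigma)^{2\ell}.\]
Now $\lambda_0/2\sigma\geq1+8\kappa^2\geq1+8/\sigma^2\geq1+2/n\geq e^{1/n}$. Therefore
\[f_I(\lambda_0)\ll e^{-2\ell/n}\ll q^{-1/(10n\log n)}.\]
Finally, $10\log n\leq n$, because $n\geq49$.
\end{proof}

\subsection{From few outliers to none}
\begin{prop}\label{prop:none}
Let $n$, $t$, $\alpha$, $\beta$ and $\lambda_0$ be as in \S\ref{subs:setup}, and let $s$ be an integer with
\[48+25\log(2rn)\leq s\leq n.\]
Choose $g_0,\dotsc,g_n\in G$ independently and uniformly. With probability tending to $1$ as $q\to\infty$, the following is true for all non-trivial irreducible $\rho$ and both signs $\varepsilon$. If
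\begin{equation}\label{eq:H}
Y_i\leq\alpha(\lambda_0-T_{J-i})+\beta\quad\text{for all $J\subset[n]$ with $|J|>n-s$ and all $i\in J$,}
\end{equation}
then $T_{[n]}\leq\lambda_0+4\beta s$.
\end{prop}
\begin{proof}
Fix $\rho$ and $\varepsilon$. For $I\subset[n]$ with $|I|\geq n-s$, let $\mathcal{E}_I$ be the event that
\begin{itemize}
\item the tuple $(g_i)_{i\in\{0\}\cup I}$ is generic, and
\item the inequality in (\ref{eq:H}) holds for all $J\subset I$ with $|J|>n-s$ and all $i\in J$.
\end{itemize}
This event depends only on the $g_i$ with $i\in\{0\}\cup I$. If $|I|>n-s$ and $i\in I$, then $\mathcal{E}_I$ implies $\mathcal{E}_{I-i}$.

For $0\leq j\leq s$ and $\gamma>0$, put
\[\lambda_j=\lambda_0+4\beta j,\qquad m_j(\gamma)=\E\left(f_I(\lambda_j)^\gamma\,1_{\mathcal{E}_I}\right),\]
where $I$ is any set with $|I|=n-s+j$. By symmetry, the choice of $I$ does not matter. Lemma \ref{lem:first} gives
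\begin{equation}\label{eq:start}
m_0(\gamma)\ll q^{-\gamma/n^2}.
\end{equation}
We claim that, for $0\leq j<s$,
\begin{equation}\label{eq:rec}
m_{j+1}(\gamma)\ll m_j\left(\tfrac{13}{12}\gamma\right)+Q^{-1/12}\,m_j(\gamma).
\end{equation}

Let $|I|=n-s+j+1$. On the event $\mathcal{E}_I$, we may apply Prop.\ \ref{prop:sum} with $\lambda=\lambda_{j+1}$. The projection $P_i$ there has rank $Df_{I-i}(\lambda_j)$. Let $\psi_i$ be the function attached to $P_i$ in Prop.\ \ref{prop:move}, with $\psi_i=0$ if $P_i=0$. The sum in Prop.\ \ref{prop:sum} has a bounded number of terms, and so
\[f_I(\lambda_{j+1})^\gamma\,1_{\mathcal{E}_I}\ll\sum_{i\in I}\ \sum_{W\in\mathcal{W}_i}f_{I-i}(\lambda_j)^\gamma\;\psi_i(W(g_0,\dotsc,g_n))^\gamma\;1_{\mathcal{E}_{I-i}}.\]

Consider one term, and condition on all the elements other than $g_i$. This determines $P_i$, $f_{I-i}(\lambda_j)$ and the event $\mathcal{E}_{I-i}$. Suppose that the event holds. The words $w$ in Prop.\ \ref{prop:sum}(a) have bounded length, which is at most $L$ once $q$ is large. The non-trivial ones therefore take regular semisimple values. Thus $W(g_0,\dotsc,g_n)$, as a function of $g_i$, is admissible in the sense of (\ref{eq:adm}). By Prop.\ \ref{prop:move}, the conditional expectation of our term is
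\[\ll f_{I-i}(\lambda_j)^\gamma\left(f_{I-i}(\lambda_j)^{\gamma/12}+Q^{-1/12}\right)1_{\mathcal{E}_{I-i}}.\]
This proves (\ref{eq:rec}).

We apply (\ref{eq:rec}) $s$ times, starting from $\gamma=1/r$, and then use (\ref{eq:start}). Since $q=Q^{1/r}$, we obtain
\[m_s(1/r)\ll\sum_{j=0}^sQ^{-(s-j)/12}\;Q^{-(13/12)^j/(r^2n^2)}.\]
If $s-j\geq48$, the first factor is at most $Q^{-4}$. Otherwise $j\geq25\log(2rn)$. As $25\log(13/12)>2$, we then have $(13/12)^j\geq4r^2n^2$, and the second factor is at most $Q^{-4}$. Hence $m_s(1/r)\ll Q^{-4}$.

If $T_{[n]}$ has an eigenvalue in $[\lambda_s,\infty)$, then $f_{[n]}(\lambda_s)\geq1/D$. By Lemma \ref{lem:chars}(a), $D\leq|G|^{1/2}\ll Q^{2r}$. So the probability that $\mathcal{E}_{[n]}$ holds and there is such an eigenvalue is at most
\[D^{1/r}m_s(1/r)\ll Q^{-2}.\]
By Lemma \ref{lem:chars}(c), there are $O(Q)$ choices of $\rho$ and $\varepsilon$. The statement can therefore fail for a generic tuple only with probability $O(1/Q)$. Lemma \ref{lem:generic} takes care of the tuples that are not generic.
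\end{proof}

\section{General conclusions and final remarks}\label{sec:concl}

\subsection{The main theorem and its consequences}
From here on, implied constants are absolute.

\begin{proof}[Proof of the main theorem]
Let $s=\lceil48+25\log(2rk)\rceil$. We are assuming $k\geq C(\log2r)^6$, where $C$ is as large as we wish. Hence $k$ is large, $s\ll k^{1/6}$ and $s\leq k/2$.

For $\rho$ non-trivial and irreducible, and $\varepsilon=\pm1$, put $Y_i=\varepsilon(\rho(g_i)+\rho(g_i)^{-1})$. On functions of mean zero, the adjacency operator is a direct sum of operators $\sum_i(\rho(g_i)+\rho(g_i)^{-1})$. It is thus enough to bound $\sum_{i=1}^kY_i$ from above, for all $\rho$ and $\varepsilon$.

{\em First pass.} Let $J\subset[k]$ with $|J|>k-s$, and let $i\in J$. We apply Prop.\ \ref{prop:none} to the elements $g_j$, $j\in J$, with $g_i$ in the role of $g_0$, and with
\[n=|J|-1,\qquad t=k^{1/3},\qquad\alpha=0,\qquad\beta=2.\]
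Here $k/2\leq k-s\leq n<k$, so that $s$ is in the permitted range. We also have
\[\sqrt k\leq\sigma\leq\sqrt{2k}+k^{1/6},\qquad\kappa\leq2k^{-1/6}\leq\tfrac1{10},\]
and so $\lambda_0+4\beta s\leq2\sqrt{2k}+O(k^{1/6})$. Condition (\ref{eq:H}) always holds, since $\|Y_j\|\leq2$ for every $j$.

The number of pairs $(J,i)$ does not depend on $q$. Hence there is an absolute constant $C_1>0$ such that, with probability tending to $1$,
\begin{equation}\label{eq:pass}
k^{1/3}Y_i+\sum_{j\in J-i}Y_j\leq2\sqrt{2k}+C_1k^{1/6}
\end{equation}
for all such $J$ and $i$, and for all $\rho$ and $\varepsilon$.

{\em Second pass.} We apply Prop.\ \ref{prop:none} again, now to $g_1,\dotsc,g_k$, with
\[n=k,\qquad t=0,\qquad\alpha=k^{-1/3},\qquad\beta=C_1k^{-1/6}.\]
(The element $g_0$ has weight $0$; we choose it independently of the others.) Now $\sigma=\sqrt{2k}$ and $\kappa\leq2k^{-1/3}\leq1/10$, and so
\[2\sqrt{2k}\leq\lambda_0\leq2\sqrt{2k}+O(k^{-1/6}).\]
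Dividing (\ref{eq:pass}) by $k^{1/3}$, we obtain
\[Y_i\leq\alpha\left(2\sqrt{2k}-T_{J-i}\right)+\beta\leq\alpha(\lambda_0-T_{J-i})+\beta.\]
This is condition (\ref{eq:H}). We conclude that, with probability tending to $1$,
\[\sum_{i=1}^kY_i\leq\lambda_0+4\beta s\leq2\sqrt{2k}+O\left(k^{-1/6}\log(kr)\right)\]
for all $\rho$ and $\varepsilon$. Since $2\sqrt{2k}-2\sqrt{2k-1}\ll k^{-1/2}$, this is (\ref{eq:main}).
\end{proof}

The corollaries follow by the usual arguments. Let $M$ be the adjacency operator divided by $2k$, and let $\omega=\lambda(\Gamma)/2k$. For $k$ large in terms of $r$ and $\epsilon$, the main theorem gives $\omega^2\leq(2+\epsilon)/k$, with probability tending to $1$.

\begin{proof}[Proof of Corollary \ref{cor:growth}]
We use Tanner's argument \cite{Ta}. The function $M1_A$ is supported on $S\cdot A$, and its values add up to $|A|$. By Cauchy's inequality,
\[|A|^2\leq|S\cdot A|\,\|M1_A\|_2^2\leq|S\cdot A|\left(\frac{|A|^2}{|G|}+\omega^2|A|\right)\leq|S\cdot A|\,|A|\,\frac{2+2\epsilon}{k}.\]
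It remains to note that $1/(1+\epsilon)\geq1-\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diam}]
Every entry of $M^\ell$ is at least $1/|G|-\omega^\ell$. Hence $\diam(\Gamma)\leq\ell$ whenever $\omega^\ell<1/|G|$. Since $\log(1/\omega)\geq\frac12\log2k-O(1)$, the statement follows for $k$ and $q$ large.
\end{proof}

\subsection{Work to do}\label{subs:todo}
The main open question is the conjecture itself, for a given $k$, and above all for $k=2$. Our method needs each generator to be a small part of the whole. The exponent $1/6$ comes from balancing $\alpha$ against $\beta$ in Lemma \ref{lem:cavity}, and can probably be improved by allowing words in which $x_i$ occurs more than twice. However, removing a generator moves the edge of the spectrum by about $k^{-1/2}$, and I would not expect this argument to resolve much less than that.

We have kept the rank fixed while $q\to\infty$. For groups of growing rank over a fixed field, and for alternating groups, the first difficulty is Lemma \ref{lem:first}. If $k$ is to stay bounded, one needs the proportion of outliers in a representation of dimension $D$ to be at most a fixed negative power of $D$.

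Finally, the randomness of the generators enters only through Lemma \ref{lem:generic} and Prop.\ \ref{prop:move}. It would be interesting to find explicit generators, in $\SL_3(\mathbb{Z}/p\mathbb{Z})$ say, for which a substitute for the latter can be proved.

\end{document}
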